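# The bond percolation threshold of the random planar graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the bond percolation threshold of the uniform random planar graph on $n$ labelled vertices. It is an explicit constant $p_c\approx0.38149$. For $p\le p_c$ all clusters have $o(n)$ vertices, and for $p>p_c$ there is a unique giant cluster. The same constant is almost surely the threshold of the uniform infinite planar graph, which does not percolate at $p_c$.

## 1. Introduction

Let $\mathbf G_n$ be uniform among connected simple planar graphs on $\{1,\dots,n\}$. No embedding is chosen. Each edge is declared open independently with probability $p$.

**Previous results.** Exact thresholds are known for random planar *maps* with a spatial Markov property.

- Angel [1] treated site percolation on triangulations.
- Angel and Curien [2] treated bond and face percolation on half-plane maps. Their key idea is to leave the state of each edge unexamined until it is needed, which turns the exploration of a cluster into a random walk.
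- Ménard and Nolin [14] found the bond threshold $1/2$ for the uniform infinite planar map.
- Budd and Curien [9] give the thresholds of general bipartite Boltzmann half-plane maps. Clusters in finite Boltzmann maps are studied in [6, 11].

For planar *graphs*, the enumeration [5, 12], the size of the 3-connected core [13] and the local limit [15] are known. The peeling method does not apply to them directly. To my knowledge, neither their percolation threshold nor the existence of a sharp threshold for a giant cluster was known.

**The constant.** For $a\in(0,1)$ put $b=1-a$, $P=ab$, $U=(1-P)^3$, $E=(2+P)(b-a)$, and
$$x=\frac{a^3(1+b)}{b^3(1+a)},\qquad y=\frac{4b^3}{(1+a)(1+b)^2},\qquad D=\frac{3b^2}{4a(1+b)},\qquad S(z)=\frac{xz^2}{1+xz}.$$
Define
$$\Lambda=\frac{10a^7-13a^6+6a^5+6a^4-3a^2+5a-5}{3a^5}+\frac{U(5U-27P^2)}{3\pi P^5}\arccos\frac{-E}{2\sqrt U}+\frac{\sqrt3\,E(10U-9P^2)}{8\pi P^4},$$
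$$r=1-\frac{(2+P)\Lambda-4a^3(1+b)}{3P^2},\qquad d=(1-r)D.$$
Let $t\approx0.6263716633$ be the constant of [5, 12], which solves
$$\frac{1+2t}{(1+3t)(1-t)}\exp\left(-\frac{t^2(1-t)(18+36t+5t^2)}{2(3+t)(1+2t)(1+3t)^2}\right)=2.$$
Take $a=(1-t)/(1+t)$ and set
$$\boxed{\,p_c=2-(1+d)\exp\left(-\frac12\Big[S(D)-S(rD)+\frac d{1+d}-by\Big]\right).}\tag{1}$$
Numerically, $a\approx0.229731$, $\Lambda\approx0.066365$, $r\approx0.37598$ and $p_c\approx0.38149$.

Let $\mathbf G_\infty$ be the uniform infinite planar graph [15]. Let $\theta(p)$ be the probability, averaged over $\mathbf G_\infty$, that its root lies in an infinite cluster.

**Theorem 1.**

1. *If $p\le p_c$, then $\mathbf G_\infty$ almost surely has no infinite cluster. If $p>p_c$, it almost surely has one. In particular, $\theta(p)>0$ if and only if $p>p_c$.*
2. *For every $p$, the largest cluster of $\mathbf G_n$ has $\theta(p)n+o_{\mathbb P}(n)$ vertices, and the second largest has $o_{\mathbb P}(n)$. The same holds for the uniform planar graph that is not required to be connected.*

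**Method.** We apply the Angel–Curien exploration to maps with weight $x$ per vertex (Sections 2–4). We then compute exactly the critical probability that the two ends of an edge are connected (Section 5). These maps and $\mathbf G_n$ have comparable 3-connected cores, and the connection probability converts one threshold into the other (Sections 6–8). Passing from maps to graphs through the core is an idea used for other questions in [10, 15].

**Results used.** Besides standard singularity analysis and stable limit theorems, we use the following facts.

- **(P1)** [5, 12] The number of connected labelled planar graphs is $c_n\sim Cn^{-7/2}\rho^{-n}n!$, and $\sum_n nc_n\rho^n/n!=(1+3t)(1-t)^3/(16t^3)$. At this last value, the exponential generating function of planar networks (Section 6) equals $3t^2/((1-t)(1+3t))$ and has finite derivative. For $a=(1-t)/(1+t)$ these two numbers are $x$ and $D$.
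- **(P2)** [13] The largest 3-connected component of $\mathbf G_n$ has $\gamma n+O_{\mathbb P}(n^{2/3})$ edges, where $\gamma\approx1.79$. The largest component of a uniform planar graph has $n-O_{\mathbb P}(1)$ vertices.
- **(P3)** [15, Theorem 1.1] The conditional law, given $\mathbf G_n$, of $\mathbf G_n$ rooted at a uniform vertex converges in probability to the law of $\mathbf G_\infty$, for the local topology.

**Two definitions.** For a finite percolated graph $H$, let $\chi_K(H)$ be the number of vertices in clusters with at least $K$ vertices. For a cluster $\mathcal C$, let $H-\mathcal C$ be the graph induced on the other vertices, keeping both open and closed edges. Let $\bar\chi_K(H)$ be the minimum over $\mathcal C$ of the number of vertices in components of $H-\mathcal C$ with at least $K$ vertices.

A random sequence of percolated graphs with $O(n)$ vertices is:

- *fragmented* if $\chi_{K_n}=o_{\mathbb P}(n)$ for every $K_n\to\infty$;
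- *dominated* if $\bar\chi_{K_n}=o_{\mathbb P}(n)$ for every $K_n\to\infty$.

Equivalently, $\lim_K\limsup_n\mathbb E\chi_K/n=0$, and likewise for $\bar\chi_K$. The letter $C$ denotes positive constants that may change.

## 2. Vertex-weighted maps

In Sections 2–5, $a\in(0,1)$ is arbitrary. Put
$$s=2(1-P),\quad\alpha=\frac{a^2}s,\quad\beta=\frac{b^2}s,\quad w_\bullet=\frac{a^3(1+b)}{s^2},\quad w_\circ=\frac{b^3(1+a)}{s^2}.$$
Maps are planar and rooted at a corner, and the one-vertex map is included. A map with $v$ vertices and $f$ faces has *size* $v+f$ and *weight* $w_\bullet^vw_\circ^f$. Let $\mathbf M_N$ be a map of size $N$ chosen proportionally to its weight, that is, proportionally to $x^v$. Duality exchanges $a$ and $b$.

**Theorem 2.** *The sequence $\mathbf M_N$ is fragmented for $p\le a$ and dominated for $p>a$.*

Let $M(g)$ be the total weight of maps, with $g$ marking size. The Tutte–Arquès parametrization [3, 17] states that
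$$M=A_1A_2(1-2A_1-2A_2),\qquad A_1=gw_\bullet+A_1^2+2A_1A_2,\qquad A_2=gw_\circ+A_2^2+2A_1A_2.$$
Differentiating gives $M'=w_\bullet A_2+w_\circ A_1$.

The system is positive, irreducible and aperiodic. It is solved by $(g,A_1,A_2)=(1,\alpha,\beta)$, where its Jacobian has Perron eigenvalue $2\alpha+2\beta+2\sqrt{\alpha\beta}=1$. This identifies its critical point [4]. By the Drmota–Lalley–Woods theorem, $g=1$ is the only singularity of $M$ in the closed unit disc, and it has type $(1-g)^{3/2}$. Thus
$$M(1)=2P^3/s^3,\qquad [g^N]M\sim CN^{-5/2}.\tag{2}$$

Let $W_\ell(g)$ count maps whose root face has degree $\ell$, with that face contributing neither weight nor size. Put $W(\zeta;g)=\sum_\ell W_\ell(g)\zeta^{-\ell-1}$. We omit $g$ when $g=1$. We have $W_0(g)=gw_\bullet$, and deleting the root edge gives
$$W_\ell(g)=\sum_{i+j=\ell-2}W_i(g)W_j(g)+gw_\circ\sum_{k\ge\ell-1}W_k(g)\qquad(\ell\ge1).$$
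With $Y=1-\zeta$, this sums to
$$WY(W+Y-1)+gw_\circ W+gw_\bullet Y=M(g).\tag{3}$$
At $g=1$, in the variables $u=W-\alpha$ and $v=Y-\beta$, it reads
$$(bu-av)^2+s\,uv(u+v)=0.\tag{4}$$
Put $c=1-\beta=(b^2+2a)/s$ and $c'=(b^2-2a)/s$, so that $|c'|<c<1$.

**Lemma 3.**

1. *$W(c)=\alpha$, $W'(c)=-a/b$, and $W_\ell\sim Cc^\ell\ell^{-5/2}$.*
2. *For each $\zeta>c$, $[g^N]W(\zeta;g)=O(N^{-5/2})$.*
3. *$[g^N]W_\ell(g)/[g^N]M\to c^{\ell-1}h(\ell)$, where $h(0)=0$ and $h(\ell)\asymp\sqrt\ell$ for $\ell\ge1$.*

*Proof.* Solving (3) at $g=1$ gives
$$2YW+Y^2-Y+w_\circ=\sqrt{(\zeta-c)^3(\zeta-c')}.\tag{5}$$
The apparent pole of $W$ at $Y=0$ is removable. Expanding at $\zeta=c$ proves part 1.

For part 2 we may assume $\zeta\in(c,1)$. The series $W(\zeta;\cdot)$ converges on the closed unit disc and solves the quadratic (3), whose discriminant is nonzero at $g=1$. It therefore has a singularity of type $(1-g)^{3/2}$ there. By positivity of its coefficients, its derivative is bounded in the disc, so the discriminant has no simple zero on the unit circle. Each of the finitely many singularities on that circle thus has exponent at least $3/2$, and singularity analysis applies.

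For part 3, expanding (3) in $1/\zeta$ expresses each $W_\ell(g)$ as a polynomial in $g$ and $M$. The required limit is $\partial W_\ell/\partial M$ at $g=1$. By (3), $\partial W/\partial M$ is the reciprocal of (5). Hence $h(0)=0$ and
$$\sum_{\ell\ge1}h(\ell)z^{\ell-1}=(1-z)^{-3/2}(1-c'z/c)^{-1/2}.$$
So $h(\ell)\sim C\sqrt\ell$. The logarithm of this series has positive coefficients, so $h(\ell)>0$ for $\ell\geq1$. ∎

## 3. No large clusters at $p=a$

**Proposition 4.** *Open each dual edge of $\mathbf M_N$ with probability $b$. The total degree of the faces in the dual cluster of the root face is tight as $N\to\infty$.*

*Proof.* We combine the dual bond exploration of [2] with Budd's edge-by-edge peeling [8].

Give each *oriented* dual edge its own coin, open with probability $b$. The set of faces reachable from the root face has the law of the dual cluster, because a breadth-first search tests each edge in at most one direction.

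Reveal the root face. At each stage the unrevealed part fills a hole with $L$ sides. An interval of $A$ sides is *active*: their coins, directed into the hole, are unexamined. The coins of the other sides are closed. Initially all sides are active.

Examine the coin of the first active side. If it is closed, that side becomes inactive. If it is open, peel the side. There are two cases.

- A new face of degree $k\ge1$ appears. Its other $k-1$ sides become active.
- The side is glued to another side of the hole, which splits in two. Reveal the part of smaller size, and call its perimeter $j$. It lies either just after or just before the peeled side.

The active sides always form an interval. We stop when $A=0$, at which point the whole cluster has been revealed.

Given the past, the hole contains a map of known perimeter and size, chosen proportionally to its weight. By Lemma 3(2), the degree of the root face, the degree of a new face and the size of a revealed smaller part are all tight. By Lemma 3(3), any fixed number of steps therefore converges in total variation to those of a Markov chain. Its transition probabilities are the weights below multiplied by $h(L_{\rm new})/h(L)$, with $h=0$ on negative integers.

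| Step | Weight | Increment of $(X,X')$ |
|---|---|---|
| closed coin | $a$ | $(-1,1)$ |
| new face of degree $k$ | $bw_\circ c^{k-2}$ | $(k-2,0)$ |
| perimeter $j$ enclosed after the side | $bW_jc^{-j-2}$ | $(-j-2,0)$ |
| perimeter $j$ enclosed before the side | $bW_jc^{-j-2}$ | $(-1,-j-1)$ |

Here $(X,X')$ is an auxiliary process started at $(A,L-A)$. We always have $L=X+X'$, and $A\le X$ as long as $A>0$.

The weights sum to $1$, since $w_\circ=\beta(c-2\alpha)$. They thus define a random walk. By Lemma 3(1), the mean increment of $X'$ is $a+bW'(c)=0$. That of $X+X'$ is
$$b\left[\frac{w_\circ(1-2\beta)}{c\beta^2}-\frac{2a}b-\frac{2\alpha}c\right]=0.$$
Each coordinate has a negative tail asymptotic to a multiple of $k^{-3/2}$ and an exponentially bounded positive tail. Large jumps never occur in both coordinates at once. So the displacement of the walk, with time scaled by $L^{3/2}$ and space by $L$, converges to a pair of independent centred $3/2$-stable processes.

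Such a process stays uniformly close on $[0,1]$ to any given linear function through the origin with positive probability. Take slopes $-2$ and $2$. For large $L$ we get that, with probability bounded below, the walk keeps $X+X'\ge L/2$ for $\lfloor L^{3/2}\rfloor$ steps and ends with $X\le0$. On this event the density $h(L_{\rm end})/h(L)$ of the chain relative to the walk is bounded below.

For bounded $L$, the chain stops within $L$ steps with probability at least $a^L$. Hence from every state it stops within a prescribed finite time with probability bounded below. By the Markov property it stops almost surely, which proves tightness. ∎

Exchange $a$ and $b$ and dualize. At $p=a$, the cluster of the root vertex then has tight size. The root is a uniform corner, so
$$\mathbb E\chi_K\le2N\,\mathbb P(\text{the root cluster has at least }K\text{ vertices}).$$
By monotonicity, $\mathbf M_N$ is fragmented for all $p\le a$.

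## 4. Interfaces and the supercritical phase

Let $0<p<1$ and $q=1-p$. Let $F_i(g)$ be defined like $W_i(g)$, but with each map also weighted by the probability that all edges of its root face are open. Put $F(z)=\sum_iF_i(g)z^{-i-1}$. A star denotes the dual quantity, obtained by exchanging $a\leftrightarrow b$ and $p\leftrightarrow q$.

**Lemma 5.** *As formal series,*
$$F\big(p\zeta+qW(\zeta;g)\big)=\frac{W(\zeta;g)}p,\qquad F_i(g)=\frac{[\zeta^{-1}]\big(p\zeta+qW(\zeta;g)\big)^{i+1}}{q(i+1)}.\tag{6}$$

*Proof.* For each edge with both sides on the root face, write its factor $p$ as $p^2+pq$. Call the edge marked if the second term is chosen. Unmarked edges now contribute $p$ per side on the root face.

Marked edges are bridges. After deleting them, the component of the root is an arbitrary map, of perimeter $\ell$ say. It has $\ell+1$ boundary corners if the root corner is counted as two. At each hangs a sequence of marked bridges leading to structures of the same kind. Therefore
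$$F(z)=\sum_\ell W_\ell(g)\,p^\ell\big(z-pqF(z)\big)^{-\ell-1}.$$
Setting $\zeta=z/p-qF(z)$ gives the first identity. For the second, take formal residues:
$$qF_i=-\operatorname{Res}z^i\zeta\,dz=\operatorname{Res}\frac{z^{i+1}}{i+1}\,d\zeta.\qquad∎$$

We next cut along an interface, as in [6, 7]. Place a dual vertex in each face and join it by a *spoke* to each corner of that face. This creates one quadrangle per edge. Split the quadrangle by the edge if it is open, and by the dual edge otherwise.

The resulting triangles, glued along spokes, form cyclic strips called *loops*. Each loop separates a primal cluster from a dual cluster. By the Jordan curve theorem, the clusters of both kinds are the nodes of a tree whose edges are the loops.

Suppose the loop through the root spoke has $i$ triangles based on primal edges and $j$ based on dual edges. Cutting it out leaves a percolated map counted by $F_i$, a dual one counted by $F_j^*$, and a word recording the order of the triangles. Any such triple can be glued back in a unique way. So these configurations have total weight
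$$\binom{i+j}iF_i(g)F_j^*(g).\tag{7}$$
The size of a side of a loop is its number of primal and dual vertices.

**Lemma 6.** *If $p\ne a$, the smaller side of the root loop of $\mathbf M_N$ has size $m$ with probability at most $Cm^{-5/2}$, uniformly in $N$.*

*Proof.* Put $\lambda=p\zeta+qW(\zeta)$ and $\lambda^*=q\zeta^*+pW^*(\zeta^*)$. At $\zeta=c=1-\beta$ and $\zeta^*=c^*=1-\alpha$, Lemma 3 gives $\lambda+\lambda^*=1$. The two derivatives there are $p-qa/b$ and $q-pb/a$. One of them is negative, so we can fix $\zeta>c$ and $\zeta^*>c^*$ with $\lambda+\lambda^*<1$.

By (6) and positivity,
$$[g^m]F_i\le\frac{\zeta}{q(i+1)}[g^m]\big(p\zeta+qW(\zeta;g)\big)^{i+1}.$$
One of the $i+1$ factors must contribute an exponent at least $m/(i+1)$. Lemma 3(2) then gives
$$[g^m]F_i\le C(i+1)^{5/2}\lambda^im^{-5/2},$$
and likewise for $F_j^*$. Since $\lambda+\lambda^*<1$, these bounds are summable in (7). By (2), the probability in question is at most $Cm^{-5/2}(N-m)^{-5/2}N^{5/2}$, and $m\le N/2$. ∎

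*End of the proof of Theorem 2.* Let $a<p<1$. Let $\Sigma_K$ be the sum of the sizes of the smaller sides, over all loops whose smaller side has size at least $K$. Each loop contains a spoke, so Lemma 6 and uniform rooting give
$$\mathbb E\Sigma_K\le CNK^{-1/2}.$$

Weight each node of the cluster tree by its number of primal or dual vertices. Choose a centroid $\mathcal C$, so that every branch at $\mathcal C$ has weight at most $N/2$. The branches correspond to the faces of the plane graph $\mathcal C$. Those of weight at least $K$ have total weight at most $\Sigma_K$.

If $\Sigma_K\le N/2$, then $v(\mathcal C)+Kf(\mathcal C)\ge N/2$. By Euler's formula, $\mathcal C$ then has at least $N/(2K)-2$ edges. Since $q<b$, Proposition 4 and uniform rooting show that a dual cluster this large exists with probability $o(1)$.

So $\mathcal C$ is primal with probability at least $1-CK^{-1/2}-o(1)$. In that case each component of $\mathbf M_N-\mathcal C$ lies in one branch, and $\bar\chi_K\le\Sigma_K$. Hence $\limsup_N\mathbb E\bar\chi_K/N\le CK^{-1/2}$. ∎

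## 5. An exact connection probability

Take $p=a$ and $g=1$. Let $Q$ be the total weight of percolated maps with at least one edge in which no open path avoiding the root edge joins the two ends of that edge. Related cut-edge events were estimated asymptotically in [11]. We need an exact value.

**Proposition 7.** $Q=P^3\Lambda/s^4$.

*Proof.* **Step 1: a series.** The quantity $aQ$ is the weight of configurations in which the root edge is open and is a bridge of its cluster. Equivalently, the root loop starts with a primal triangle, and the map on its primal side has a bridge as root edge. Such maps of perimeter $i$ have weight $a\sum_{k+l=i-2}F_kF_l$. The decomposition (7) gives
$$Q=\sum_{k,l,j}\binom{k+l+1+j}jF_kF_lF_j^*,\qquad M(1)=\sum_{i,j}\binom{i+j}jF_iF_j^*.\tag{8}$$

**Step 2: parametrization.** Put $\Pi(\eta)=\eta(\eta-b)(\eta+a)$. The cubic (4) is parametrized by
$$W=\alpha\Big(1-\frac b{\eta(\eta+a)}\Big),\qquad Y=\beta\Big(1-\frac a{\eta(\eta-b)}\Big).$$
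Along it,
$$z:=a(1-Y)+bW=z_c+\frac{P^2}{s\,\Pi(\eta)},\qquad z_c=ac+b\alpha.$$
As $\eta\to b$ we have $Y\to\infty$ and $W\to0$, so this is the branch $W=W(1-Y)$. By (6), $F(z)=W/a$ there. By the symmetry of (3), near $\eta=-a$ we have $Y=W^*(1-W)$, and so $F^*(1-z)=Y/b$.

Write $z=z_c+P^2/(s\omega)$. For $\omega>0$, let $\eta=\eta(\omega)>b$ be the largest root of $\Pi(\eta)=\omega$. By (6), $F_i=O(z_c^i)$ and $F_j^*=O((1-z_c)^j)$. Analytic continuation therefore gives
$$F(z)=\frac as\Big(1-\frac{b(\eta-b)}\omega\Big)\qquad(z>z_c).\tag{9}$$
In particular $F(z_c)<\infty$.

Write the root of $\Pi=\omega$ near $-a$ as $\varphi(\omega)-a$. Then $\varphi(0)=0$ and
$$\varphi(a-\varphi)(1-\varphi)=\omega,\qquad F^*(1-z)=\frac bs\Big(1-\frac{a\varphi(\omega)}\omega\Big).$$
Let $\omega_+$ be the positive critical value of $\Pi$. The smallest root stays real and simple for real $\omega<\omega_+$, so $\varphi$ extends analytically to $\mathbb C\setminus[\omega_+,\infty)$. It is $O(|\omega|^{1/3})$ at infinity. Factoring out the real root $\eta$ gives its values on the upper side of the cut:
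$$\varphi=\tfrac12\big(1-\eta+i\sqrt\Delta\big),\qquad\Delta=3\eta^2+2(a-b)\eta-1.\tag{10}$$

**Step 3: an integral.** The function $F^*$ is thus bounded and analytic off a real segment. By Cauchy's formula, $F_j^*=\int\xi^j\,\sigma(d\xi)$, where
$$\xi=1-z_c-\frac{P^2}{s\omega},\qquad\sigma(d\xi)=\frac{P^3}{2\pi s^2}\sqrt\Delta\,\frac{d\omega}{\omega^3},\qquad\omega>\omega_+.$$
The bound on $F_j^*$ forces $|\xi|\le1-z_c$ on the support of $\sigma$. Since $F(z_c)<\infty$, we may sum (8) under the integral:
$$\int d\sigma=w_\circ,\qquad\int F(1-\xi)\,d\sigma=M(1),\qquad\int F(1-\xi)^2\,d\sigma=Q.$$
Expand $(F-a/s)^2$ and use (2) and (9). This yields
$$\frac{s^4Q}{P^3}=4a-\frac{1+a}a+\frac{P^2}{2\pi}J,\qquad J=\int_{\omega_+}^\infty(\eta-b)^2\sqrt\Delta\,\frac{d\omega}{\omega^5}.\tag{11}$$

**Step 4: evaluation.** By (10),
$$(\eta-b)^2\sqrt\Delta=\tfrac13\Pi'(\eta)\sqrt\Delta+\tfrac23\operatorname{Im}\big[2(1+b)\varphi^2+(2b^2-b-2)\varphi\big].$$
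Write $J=J_1+J_2$ accordingly.

The discriminant of $\Pi-\omega$ gives $\Pi'(\eta)^2\Delta=27\omega^2+2E\omega-P^2$. Also $E^2+27P^2=4U$. Substitute $P^2/\omega=E-2\sqrt U\cos\vartheta$, and put $\vartheta_0=\arccos(E/(2\sqrt U))$. Then
$$J_1=\frac{4U}{3P^7}\int_{\vartheta_0}^\pi(E-2\sqrt U\cos\vartheta)^2\sin^2\vartheta\,d\vartheta=\frac{2U(5U-27P^2)}{3P^7}(\pi-\vartheta_0)+\frac{\sqrt3\,E(10U-9P^2)}{4P^6}.$$

For $k=1,2$, Cauchy's formula gives $\int_{\omega_+}^\infty\operatorname{Im}(\varphi^k)\,\omega^{-5}d\omega=\pi[\omega^4]\varphi^k$. By Lagrange inversion,
$$[\omega^4]\varphi=\frac{5(1+2a+2a^2+a^3)}{a^7},\qquad[\omega^4]\varphi^2=\frac{5+8a+5a^2}{a^6}.$$
Therefore
$$J_2=\frac{2\pi}{3a^7}\big(10a^5-5a^4-11a^3-8a^2-5a-5\big).$$
Substituting $J_1+J_2$ in (11) gives $\Lambda$. ∎

As a check, $a=1/2$ gives $J_1=972\pi$, $J_2=-928\pi$ and $Q=1/864$. This equals $(M(1)-w_\bullet w_\circ)/2$, as self-duality requires.

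## 6. Networks

From now on $a=(1-t)/(1+t)$. A *network* is a connected graph with two distinct ordered poles that becomes nonseparable when an edge is added between the poles. Its other vertices are *inner*. We use two weighted families.

- A *map network* is a rooted nonseparable map with at least two edges, with its root edge deleted. It has weight $x$ per inner vertex and $y$ per edge.
- A *graph network* is a simple network that stays planar when its poles are joined. Its $k$ inner vertices are labelled, and it has weight $x^k/k!$.

Graph networks have total weight $D$ by (P1). We check that map networks do too.

A map with at least one edge consists of its root block $\mathfrak b$ with an arbitrary map inserted in each corner [16]. Since $y=w_\circ\big(M(1)/(w_\bullet w_\circ)\big)^2$, the maps with root block $\mathfrak b$ have total weight
$$w_\bullet w_\circ\,x^{v(\mathfrak b)-1}y^{e(\mathfrak b)}.\tag{12}$$
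The block is a loop, a bridge, or a network together with the root edge. So the total weight $D'$ of map networks satisfies $M(1)/(w_\bullet w_\circ)=1+y+xy+xyD'$. This gives $xyD'=3P^2/(2+P)^2$, that is, $D'=D$.

Normalize both families to probability laws. Let $R_{\rm map}(p)$ and $R_{\rm gr}(p)$ be the probabilities that the poles are connected under $p$-percolation. Both functions are increasing homeomorphisms of $[0,1]$.

**Proposition 8.** $R_{\rm map}(a)=r=R_{\rm gr}(p_c)$.

*Proof.* Inserted maps do not affect connections within the root block. So (12) and Proposition 7 give
$$\frac\Lambda{2+P}=\frac Q{w_\bullet w_\circ}=xy+xyD\big(1-R_{\rm map}(a)\big).$$
This says that $R_{\rm map}(a)=r$.

Let $p=R_{\rm gr}^{-1}(r)$. Percolate map networks at $a$ and graph networks at $p$. In both families, connected poles have weight $rD$ and disconnected poles have weight $d$.

Every network is uniquely one of the following [5, 13, 16]: an edge, a series composition, a parallel composition, or a rooted 3-connected object whose root edge is deleted and whose other edges are replaced by networks.

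The weight $S$ of series networks satisfies $S=xD(D-S)$, so it is $S(D)$. Their poles are connected exactly when the poles of every part are, which has weight $S(rD)$ by the same equation. This holds in both families.

Map networks of the last type with disconnected poles have weight
$$H=\sum_Tx^{v(T)-2}D^{e(T)-1}\,\mathbb P_r(\text{the poles are disconnected in }T\text{ minus its root edge}),$$
where $T$ ranges over rooted 3-connected maps. For graph networks this weight is $H/2$, since a 3-connected planar graph has exactly two embeddings by Whitney's theorem.

A parallel composition has disconnected poles exactly when all its parts do. For maps, the parts form a sequence of non-parallel networks. For graphs, they form a set of non-parallel networks other than the edge, together with an optional edge. Therefore
$$\frac d{1+d}=by+S(D)-S(rD)+H,\qquad 1+d=(2-p)\exp\Big(S(D)-S(rD)+\frac H2\Big).$$
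Eliminating $H$ shows that $p$ is given by (1). ∎

## 7. From maps to graphs

**Proposition 9.** *The sequence $\mathbf G_n$ is fragmented for $p\le p_c$ and dominated for $p>p_c$.*

*Proof.* We may assume $0<p<1$. Define $p'$ by $R_{\rm map}(p')=R_{\rm gr}(p)$. By Proposition 8, $p'\le a$ if and only if $p\le p_c$.

Fix $B>0$, and let $\mathcal T_n$ be the set of rooted 3-connected maps $T$ with $|e(T)-\gamma n|\le Bn^{2/3}$. Define a measure $\nu_n$ on percolated elements of $\mathcal T_n$ by giving $T$ mass
$$n^{11/6}x^{v(T)}D^{e(T)}$$
and percolating it with parameter $R_{\rm gr}(p)$. Write $\|\nu_n\|$ for its total mass.

**Step 1: from maps to the core.** Given $T\in\mathcal T_n$, replace each non-root edge by an independent random map network. Then insert in every corner an independent map chosen proportionally to its weight. Call the result $\Phi(T)$. All ingredients can be recovered from it. By (12), the weight of an outcome is a constant times $x^{v(T)}D^{e(T)}$ times its probability.

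Percolate $\Phi(T)$ at $p'$, except that the root edge is open with probability $R_{\rm gr}(p)$. This exception changes probabilities by a bounded factor. Call an edge of $T$ open if its network connects its poles. This is independent percolation on $T$ with parameter $R_{\rm gr}(p)$.

Corners correspond to half-edges, so each edge $e$ of $T$ has a *piece*, consisting of its network and the maps inserted at that network's half-edges. Single out one of these inserted maps. Let $Z_e$ be its number of edges, and let $X_e$ count the other edges of the piece.

The $Z_e$ are i.i.d., with $\mathbb P(Z_e=k)\sim Ck^{-5/2}$ by (2). They are independent of the $X_e$ and the percolation on $T$. The non-root $X_e$ are i.i.d. with $\mathbb P(X_e=k)=O(k^{-5/2})$, because adding a root edge embeds these objects in the set of maps, preserving weights up to a constant. Let $\mu=\mathbb E(X_e+Z_e)$ for a non-root edge, and put $N=\lfloor\mu\gamma n\rfloor$.

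The sum $\sum X_e$ has fluctuations $O_{\mathbb P}(n^{2/3})$. Apply Gnedenko's local limit theorem to $\sum Z_e$, recalling that the $3/2$-stable density is everywhere positive. For each $\varepsilon>0$ we get $\delta>0$ such that, for large $n$, every $T\in\mathcal T_n$ and every set $\mathcal E$ of percolated cores,
$$\mathbb P\big(\Phi(T)\text{ has size }N,\ T\in\mathcal E\big)\ge\delta n^{-2/3}\big(\mathbb P(T\in\mathcal E)-\varepsilon\big).$$
Sum over $T$ with weights $x^{v(T)}D^{e(T)}$ and use (2). For some $\delta'=\delta'(\varepsilon)>0$,
$$\mathbb P(\mathbf M_N\text{ arises from a percolated core in }\mathcal E)\ge\delta'\big(\nu_n(\mathcal E)-\varepsilon\|\nu_n\|\big).\tag{13}$$
Taking $\mathcal E$ to be everything shows that $\|\nu_n\|$ is bounded. It follows that $\nu_n(\mathcal E_n)\to0$ whenever the left side of (13) tends to $0$ for $\mathcal E_n$.

Clusters of $T$ are traces of clusters of $\Phi(T)$, so $\chi_K(T)\le\chi_K(\Phi(T))$. We also have $\bar\chi_K(T)\le\bar\chi_K(\Phi(T))$. To see this, let $\mathcal C$ be an optimal cluster of $\Phi(T)$.

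- If $\mathcal C$ meets $T$, it avoids every piece whose two poles it avoids. Each component of $T-\mathcal C$ then lies in a component of $\Phi(T)-\mathcal C$.
- Otherwise $\mathcal C$ lies inside one piece. All vertices of $T$ then lie in one component of $\Phi(T)-\mathcal C$, and the inequality is immediate.

By Theorem 2 and (13), $T$ is fragmented if $p\le p_c$ and dominated if $p>p_c$, with convergence understood in $\nu_n$-measure.

The root vertex degree of $\mathbf M_N$ is tight by Section 3, and degrees in $T$ are at most those in $\Phi(T)$. So, in the same sense, for every $K_n\to\infty$,
$$\sum_{v\in T}\deg_T(v)\mathbf 1_{\{\deg_T(v)>K_n\}}=o(n).\tag{14}$$

**Step 2: the core of $\mathbf G_n$.** Given $T\in\mathcal T_n$, replace every edge by an independent random graph network. Then attach at every vertex an independent vertex-rooted connected planar graph, where each labelled such graph with $k$ vertices has probability $\rho^k/(xk!)$. Call the result $\Psi(T)$.

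It has a *vertex piece* for each vertex of $T$, namely the graph attached there. It also has an *edge piece* for each edge of $T$, namely the network with the graphs attached at its inner vertices. The pieces are independent, and both kinds have finite mean size by (P1). Percolation at $p$ on $\Psi(T)$ induces percolation at $R_{\rm gr}(p)$ on $T$.

This is the standard decomposition of a connected planar graph with a distinguished 3-connected component [13]. Each such component has $4e(T)$ rooted embeddings. So (P1) gives, for any property $\mathcal E$ not depending on labels or rooting,
$$\mathbb P(\mathbf G_n\text{ has a core in }\mathcal T_n\text{ satisfying }\mathcal E)\le Cn^{5/2}\sum_{T\in\mathcal T_n}x^{v(T)}D^{e(T)}\,\mathbb P\big(v(\Psi(T))=n,\ \mathcal E\big).\tag{15}$$

By (P1) and the local limit theorem, the total size of $k$ vertex pieces takes any given value with probability $O(k^{-2/3})$. There are at least $e(T)/3$ vertex pieces, and they are independent of the percolation on $T$. So if $\mathcal E$ depends only on the percolated core, (15) is at most $C\nu_n(\mathcal E)$.

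Let $B\to\infty$ and use (P2). The largest 3-connected component of $\mathbf G_n$ then satisfies (14), and it is fragmented for $p\le p_c$ and dominated for $p>p_c$.

We also need that few pieces carry little mass. Fix $\varepsilon>0$ and $\delta_n\to0$. Let $\mathcal E$ be the event that some set of at most $\delta_nn$ pieces has total size more than $\varepsilon n$. Split the pieces into two fixed groups, each containing about half the vertex pieces.

On $\mathcal E$, one group contains at most $\delta_nn$ pieces of total size more than $\varepsilon n/2$. This has probability $o(1)$, because piece sizes are integrable. Given that group, the other group brings the total size to exactly $n$ with probability $O(n^{-2/3})$. So (15) is $o(\|\nu_n\|)=o(1)$.

**Step 3: from the core to $\mathbf G_n$.** Let $T$ now be the largest 3-connected component of $\mathbf G_n$. The *territory* of a vertex $v\in T$ consists of $v$ and the non-core vertices of all pieces incident to $v$. The sizes of the territories sum to at most $2n$. By (14) and the end of Step 2, the territories of any $o_{\mathbb P}(n)$ core vertices have total size $o_{\mathbb P}(n)$.

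Let $K_n\to\infty$ and $L=K_n^{1/3}$. If $p\le p_c$, let $\mathcal A$ be the family of clusters of $\mathbf G_n$. If $p>p_c$, let $\mathcal A$ be the family of components of $\mathbf G_n-\mathcal C$, where $\mathcal C$ is the cluster whose trace on $T$ attains $\bar\chi_L(T)$.

A member of $\mathcal A$ that meets $T$ is covered by the territories of its core vertices. A member that misses $T$ lies in a single territory. Consider the members with at least $K_n$ vertices.

- Those with at least $L$ core vertices contain $o_{\mathbb P}(n)$ core vertices in total, by Step 2.
- Those that meet $T$ in fewer than $L$ vertices each contain a core vertex whose territory has size at least $L^2$. There are at most $2n/L^2$ such vertices, so these members contain at most $2n/L$ core vertices in total.
- Those that miss $T$ lie in territories of size at least $K_n$, of which there are at most $2n/K_n$.

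All these members are thus covered by the territories of $o_{\mathbb P}(n)$ core vertices. Their total size is $o_{\mathbb P}(n)$. ∎

## 8. Proof of Theorem 1

The cases $p=0$ and $p=1$ are trivial, so let $0<p<1$. Let $\theta_K$ be the probability that the root cluster of $\mathbf G_\infty$ has at least $K$ vertices. This is a local event, so (P3) gives $\mathbb E[\chi_K/n\mid\mathbf G_n]\to\theta_K$ in probability.

Changing one edge changes $\chi_K$ by at most $2K$, and there are at most $3n$ edges. The Efron–Stein inequality therefore gives
$$\chi_K/n\to\theta_K\quad\text{in probability}.\tag{16}$$
Also $\theta_K\downarrow\theta(p)$. Since any finite path can be opened at positive cost, $\theta(p)>0$ if and only if an infinite cluster exists with positive probability.

**The case $p\le p_c$.** Proposition 9 and (16) give $\theta(p)=0$. Fragmentation also shows that the largest cluster of $\mathbf G_n$ has $o_{\mathbb P}(n)$ vertices.

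**The case $p>p_c$.** Fix $\varepsilon>0$. By Proposition 9 there is $K$ such that, for large $n$, a uniform vertex $o$ is within distance $K$ of the cluster $\mathcal C$ attaining $\bar\chi_K$ with probability at least $1-\varepsilon$.

Fix $L$. If $|\mathcal C|<L$, the $K$-neighbourhood of $\mathcal C$ has diameter at most $2K+L$. Balls of fixed radius around $o$ have tight size by (P3). So the probability that $|\mathcal C|<L$ and $o$ lies in this neighbourhood tends to $0$.

Passing to the local limit, the root of $\mathbf G_\infty$ is within distance $K$ of a cluster with at least $L$ vertices with probability at least $1-\varepsilon$. Let $L\to\infty$ and then $\varepsilon\to0$. By local finiteness, $\mathbf G_\infty$ almost surely has an infinite cluster.

By (16), we can choose $K_n\to\infty$ so slowly that $K_n=o(n)$ and $\chi_{K_n}/n\to\theta(p)$ in probability. Let $\mathcal C$ attain $\bar\chi_{K_n}$. Every other cluster lies in a component of $\mathbf G_n-\mathcal C$. Hence every other cluster has at most $K_n+\bar\chi_{K_n}=o_{\mathbb P}(n)$ vertices, and
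$$|\mathcal C|=\chi_{K_n}+o_{\mathbb P}(n)=\theta(p)n+o_{\mathbb P}(n).$$

Finally, the largest component of a uniform planar graph has $n-O_{\mathbb P}(1)$ vertices by (P2). Given its vertex set, it is a uniform connected planar graph. The conclusions therefore hold for that model too. ∎
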